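\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\p{{\mathbb P}}
\def\Supp{\operatorname{Supp}}
\def\ord{\operatorname{ord}}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\sect}[1]{\par\bigskip\noindent{\bf #1}\par\nopagebreak\medskip}
\newcommand{\pf}{\par\medskip\noindent{\it Proof:} }

\begin{document}
\title{Exceptional sets and the structure of varieties\\ with a polarized endomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\sect{1. Introduction}

Let $X$ be a normal complex projective variety. An endomorphism $f$ of $X$ is {\it polarized} if $f^*L\sim qL$ for an ample divisor $L$ and an integer $q>1$. A subvariety $W$ is {\it completely invariant} if $f^{-1}(W)=W$, and {\it exceptional} if it is completely invariant for an iterate of $f$.

Amerik and Campana \cite{AC} bounded the number of exceptional points on $\p^2$. On $\p^n$ there are now sharp bounds \cite{CL}, and exceptional subvarieties are known to be linear \cite{LM,MY}. On a singular variety the exceptional subvarieties play a further role: they are the only centres which can be blown up without losing the endomorphism. One therefore cannot study $X$ by resolving it, and the structure theory of Meng--Zhang \cite{MZ} and Yoshikawa \cite{Y1} assumes that $X$ has Kawamata log terminal (klt) singularities. Much less is known about arbitrary uniruled $X$ (see \cite{NZ}). If $K_X$ is $\Q$-Cartier, then $X$ is log canonical (lc) \cite{BH}, but the cone over an elliptic curve shows that it need not be klt.

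We prove that the klt condition can always be achieved.

\hd{Theorem 1:} {\it Let $f$ be a polarized endomorphism of a normal complex projective variety $X$. There is a birational morphism $Z\to X$, with $Z$ projective, $\Q$-factorial and klt, such that an iterate of $f$ lifts to a polarized endomorphism of $Z$.}

\medskip

Recall that $Y$ is {\it of Fano type over} $A$ if there is a klt pair $(Y,D)$ with $-(K_Y+D)$ ample over $A$. A finite cover is {\it quasi-\'etale} if it is \'etale in codimension one. The Albanese map of a singular variety will mean that of a resolution, so it is in general only a rational map. Together with \cite{Y1}, Theorem 1 gives a structure theorem with no hypothesis on the singularities.

\hd{Theorem 2:} {\it Let $X$ and $f$ be as in Theorem 1. There is a quasi-\'etale cover $X'\to X$, to which an iterate of $f$ lifts, such that the normalized graph $Y$ of the Albanese map $X'\dashrightarrow A$ maps onto $A$ with connected fibres and is of Fano type over $A$.}

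\medskip

Thus the non-klt singularities arise only by contracting subvarieties which map non-trivially to an abelian variety, and then taking a finite image. Here are three consequences, for $X$ and $f$ as above.

\hd{Corollary 1:} {\it $X$ is of Fano type if and only if its smooth locus has finite fundamental group. It is of Fano type as soon as $f$ has one exceptional point which is a smooth (or klt) point of $X$.}

\hd{Corollary 2:} {\it Let $D\geq 0$ be a $\Q$-divisor with $R_f+D=f^*D$, where $R_f$ is the ramification divisor; for instance, $f$ is quasi-\'etale and $D=0$. Then a birational modification of $(X,D)$ is a finite quotient of a toric log Calabi--Yau fibration over an abelian variety, in the sense of \cite{MYY}.}

\hd{Corollary 3:} {\it There is a $\Q$-divisor $D\geq 0$ with $(X,D)$ lc and $K_X+D\sim_\Q 0$.}

\medskip

Corollary 2 was proved in \cite{MYY} for log Calabi--Yau pairs with $X$ of klt type. Corollary 3 was conjectured in \cite{BG}, and proved in \cite{Y2} when $X$ is $\Q$-Gorenstein or of klt type. We deduce both from these special cases.

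One cannot replace ``klt'' by ``smooth'' in Theorem 1: multiplication by $2$ on a singular Kummer surface has no proper exceptional subvariety. Nor is there a local version of the theorem, since a cusp of a surface has finite endomorphisms which rotate the circle of its lc places by an irrational angle \cite{GR}. Two questions are not settled here. We do not prove that the fibres in Theorem 2 are toric up to a finite cover, as is conjectured, and we do not treat int-amplified endomorphisms.

The proof of Theorem 1 is an induction on the dimension, carried out for orbifolds. As in \cite{AC}, we compare the multiplicities of the direct images of the ramification divisor with their degrees. A suitable average of these direct images makes $X$ log canonical after a small modification (Section 3). If $f$ is ramified, the minimal model program gives a Fano fibration. The dual complex of its general fibre is contractible, so $f$ fixes an lc place. We extract this place and run the program again, and the dimension of the dual complex drops (Section 4). If $f$ is unramified, the dual complex may be a sphere and a different argument is needed. We show that the klt locus is a quotient of $\C^n$ by a virtually nilpotent group, and the Albanese map of a finite cover then supplies the divisor to be extracted (Section 5).

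Several ideas come from earlier work. The equivariant minimal model program is due to \cite{MZ}. The averaging formula (4) and the orbifold base of Proposition 2 are used in \cite{Y1,Y2}. Fixed points on dual complexes appear in \cite{MYY}, and divisorial eigenvaluations are extracted in \cite{LM2,Y2}. The extractions of \cite{MYY,Y2} take place over points where the variety is already of klt type, whereas our task is to remove the other points.

\sect{2. Some remarks on divisors and valuations}

Varieties carrying an endomorphism are normal and projective. We put $n=\dim X$, take $L$ very ample, and write $\deg D=D\cdot L^{n-1}$. We replace $f$ by an iterate whenever this is convenient, changing $q$ accordingly.

A rational map is {\it equivariant} if its source and target carry surjective endomorphisms which commute with it. Being polarized descends along dominant equivariant maps and lifts along generically finite ones, with the same $q$ \cite[\S 3]{MZ}. A {\it model} of $X$ is a variety with an equivariant birational map to $X$. For example, the normalized graph of an equivariant map is a model. We say that a divisor is {\it contracted} by a birational map, keeping the word ``exceptional'' for its dynamical meaning.

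The following observation will be used often.

\medskip
$(\ast)$ {\it If a finite family of subvarieties contains every component of the inverse image of each of its members, then all its members are exceptional.}
\medskip

Indeed, $f$ must permute the family.

If $W$ is completely invariant, then $f|_W$ has degree $q^{\dim W}$. In particular $f^*W=qW$ if $W$ is a prime divisor. So each cycle of exceptional divisors contains a component of $R_f$, and there are finitely many exceptional divisors. We always assume that they are completely invariant. If $X'$ is a model, then $f$ is finite on $X'$, so the divisors contracted by $X\dashrightarrow X'$ satisfy $(\ast)$. Hence the non-exceptional prime divisors, viewed as valuations, are the same on all models.

An {\it orbifold divisor} for $f$ is a finite sum $\Delta=\sum(1-1/m_P)P$, with positive integers $m_P$ equal to $1$ for exceptional $P$, such that
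$$R=R_f+\Delta-f^*\Delta\geq 0.$$
If $e_P$ is the ramification index along $P$, the coefficient of $P$ in $R$ is
\begin{equation}
\frac{e_P}{m_{f(P)}}-\frac{1}{m_P}.
\end{equation}
Such a $\Delta$ is an orbifold divisor for all iterates, and it defines one on every model, again denoted by $\Delta$. The support of $R$ contains all exceptional divisors, and $K+\Delta\sim_\Q f^*(K+\Delta)+R$, where $K=K_X$. From now on $\Delta$ is fixed.

Call a Weil divisor numerically trivial if it is the direct image of a numerically trivial divisor on a resolution. For $\Q$-Cartier divisors this is the usual notion, by the negativity lemma. Let $N(X)$ be the finite-dimensional space of Weil $\R$-divisors modulo this equivalence. Both $f^*$ and $f_*$ act on it, and $f_*f^*=q^n$.

\hd{Lemma 1:} {\it The operators $(f^*/q)^k$, $k\in\Z$, are uniformly bounded on $N(X)$. Consequently $f^*$ is semisimple with eigenvalues of modulus $q$, and $(f^*/q)^k$ tends to the identity along a sequence $k\to\infty$.}

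\pf By a general projection, an effective integral divisor $D$ of degree $\delta$ is contained in a member of $|\delta L|$. So its strict transform on a fixed resolution has degree $O(\delta)$, and effective divisors of degree one form a bounded set in $N(X)$. The operator $f^*/q$ and its inverse $f_*/q^{n-1}$ preserve effectivity and degree, and effective classes span $N(X)$.

\hd{Lemma 2:} {\it Let $\bar X\to X$ be a small projective birational morphism and $M$ a $\Q$-Cartier divisor on $\bar X$, ample over $X$. Suppose that the Weil divisor $f^*M$ is numerically equivalent to a $\Q$-Cartier divisor $M'$ on $\bar X$ which is ample over $X$. Then $f$ lifts to $\bar X$. In particular, an iterate of $f$ lifts to any small $\Q$-factorialization.}

\pf Let $X_1$ be the normalization of $\bar X$ in the field extension given by $f$. It is a small modification of $X$ on which $f^*M$ is $\Q$-Cartier and relatively ample. On a common resolution, the pull-backs of $M'$ and $f^*M$ differ numerically by a divisor $G$ contracted in $X$. Now $G$ is nef over $X_1$ and $-G$ is nef over $\bar X$, so $G=0$ by the negativity lemma. The maps to $X_1$ and to $\bar X$ then contract the same curves, so $X_1=\bar X$. For the last assertion, Lemma 1 gives $k$ with $q^{-k}f^{k*}M$ close to $M$, hence relatively ample.

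\medskip

Valuations will be real valuations of $\C(X)$, trivial on $\C$. We put $(f_*w)(a)=w(f^*a)$, and call $w$ an {\it extension} of $v$ if $f_*w=v$. Every component of the inverse image of the centre of $v$ is the centre of an extension. If $v$ is divisorial, there are weights $p_w>0$ on its extensions, with sum one, such that
$$q^{-n}v(f_*D)=\sum p_w\,w(D)$$
for every $\Q$-Cartier divisor $D$. This is the usual formula for the valuation of a norm; note that $f_*D$ is $\Q$-Cartier.

By the first sentence of the proof of Lemma 1, and intersection theory on a resolution containing the divisor of $v$, there is a constant $C_v$ such that
\begin{equation}
v(D)\leq C_v\deg D
\end{equation}
for all effective Cartier divisors $D$. Apply this to $f^k_*H$, where $H$ is a fixed effective Cartier divisor. Since $\deg f^k_*H=q^{k(n-1)}\deg H$, we obtain
\begin{equation}
\sum_{f^k_*w=v}p_w\,w(H)\leq Cq^{-k},
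\end{equation}
with $C$ independent of $k$.

For a $\Q$-divisor $\Theta\geq 0$ put
$$\Phi(\Theta)=q^{-n}f_*(R+\Theta).$$
When $K+\Delta+\Theta$ is $\Q$-Cartier, let $a_\Theta$ denote the log discrepancy for $(X,\Delta+\Theta)$. In that case $K+\Delta+\Phi(\Theta)$ is $\Q$-Cartier too, and
\begin{equation}
a_{\Phi(\Theta)}(v)=\sum p_w\,a_\Theta(w).
\end{equation}
To see this, take a rational $n$-form $\omega$. We have
$$q^{-n}f_*(\operatorname{div}f^*\omega+\Delta+\Theta)=\operatorname{div}\omega+\Delta+\Phi(\Theta).$$
Define the logarithmic order of a form along $\ord_E$ as its order plus one, and extend by homogeneity. By Hurwitz' formula, the logarithmic order of $f^*\omega$ along $w$ equals that of $\omega$ along $v$, and (4) follows. In the same way, if $K+\Delta$ is $\Q$-Cartier at the centres of $w$ and $f_*w$, then
\begin{equation}
a_0(f_*w)=a_0(w)+w(R).
\end{equation}

\sect{3. Adapted boundaries}

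Call $\Theta\geq 0$ {\it adapted} if $(X,\Delta+\Theta)$ is lc and each of its lc centres is exceptional and is not contained in $\Supp\Theta$. Here an lc centre is the centre of a divisor of log discrepancy zero, so a klt pair has none. There are finitely many lc centres, and we assume that they are completely invariant.

We shall use the following theorem of Hashizume \cite{H}. Let $D\geq 0$ be a $\Q$-divisor. Suppose that for every divisorial $v$ and every $\varepsilon>0$ there is $D'\geq D$ such that $K+D'$ is $\Q$-Cartier and $v$ has log discrepancy $>-\varepsilon$ for $(X,D')$. (The pair $(X,D)$ is then {\it pseudo-lc}.) Then there is a small projective birational morphism $\bar X\to X$ such that $K+D$ is $\Q$-Cartier and relatively ample on $\bar X$, and $(\bar X,D)$ is lc.

\hd{Proposition 1:} {\it There is a small equivariant modification $\bar X\to X$ with an adapted boundary $\Theta$. If $R\neq 0$, then $K+\Delta+\Theta$ is not pseudo-effective. If $R=0$, then $\bar X=X$, $\Theta=0$ and $K+\Delta\equiv 0$.}

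\pf Put $\psi=(f^*)^{-1}$ on $N(X)$. By Lemma 1 its minimal polynomial is $(t-1/q)P(t)$, where $P\in\Q[t]$ is positive on $[0,\infty)$. By a classical theorem of Poincar\'e and P\'olya, all coefficients of $(1+t)^NP(t)$ are positive for large $N$. So $P$ has a multiple $c(t)=\sum_{i=0}^k c_it^i$ with all $c_i$ positive and rational, and with $\sum c_i=1$. Put
$$\Theta_i=\Phi^i(0)=\sum_{j=1}^i q^{-jn}f^j_*R,\qquad \Theta=\sum_{i=0}^k c_i\Theta_i,\qquad M=K+\Delta+\Theta.$$
The class of $K+\Delta+\Theta_i$ is $\psi^i(K+\Delta)$. Hence $M\equiv c(\psi)(K+\Delta)$, and
$$f^*M\equiv qM,\qquad \deg M=-\frac{c(1/q)}{q-1}\deg R.$$

Choose $\Xi\geq 0$ with $K+\Delta+\Xi$ $\Q$-Cartier. A log resolution provides an effective Cartier divisor $H$ with $a_\Xi(w)\geq -w(H)$ for all divisorial $w$. For $j\geq k$ we have $\Phi^j(\Xi)\geq\Theta_j\geq\Theta$, and (3) and (4) give
$$a_{\Phi^j(\Xi)}(v)\geq -Cq^{-j}.$$
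So Hashizume's theorem applies to $D=\Delta+\Theta$. By Lemma 2, $f$ lifts to the resulting $\bar X$.

We check on $\bar X$ that $\Theta$ is adapted. The divisor
$$G=\Phi(\Theta)-\Theta=\sum_{i=0}^k c_i\,q^{-(i+1)n}f^{i+1}_*R$$
is effective and $\Q$-Cartier, and its support contains that of $\Theta$. If $a_\Theta(v)=0$, then (4) reads $\sum p_wa_\Theta(w)=-v(G)$. The left side is $\geq 0$ and the right side is $\leq 0$. Thus the centre of $v$ is not contained in $\Supp G$, and all extensions of $v$ have log discrepancy zero. By $(\ast)$ the lc centres are exceptional.

If $R\neq 0$, then $\deg M<0$. If $R=0$, then $\Theta=0$ and $f^*M\equiv M$. So $M\equiv 0$, and since $M$ is ample over $X$ we get $\bar X=X$.

\medskip

Let $\Theta$ be adapted. Fix a log resolution, and let $\sum E_j$ be the part of coefficient one in the crepant pull-back of $\Delta+\Theta$. By an {\it lc place} we mean any non-trivial monomial valuation along a stratum of $\sum E_j$, with real weights. The lc places form the cone over the dual complex of $\sum E_j$. This cone is independent of the resolution, and its rational rays are the divisors of log discrepancy zero.

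\hd{Lemma 3:} {\it No lc centre is contained in $\Supp R$. A divisorial valuation $w$ is an lc place if and only if $f_*w$ is, and they then have the same centre.}

\pf Near the generic point of an lc centre $W$ we have $\Theta=0$, so (5) applies there. Take a divisorial lc place with centre $W$ and an extension $w$ of it. The centre of $w$ is $W$, and $0=a_0(w)+w(R)$ forces $w(R)=0$. So $R$ avoids the generic point of $W$, and $f_*$ preserves the log discrepancy of valuations centred there.

\medskip

The next lemma says that the lc centres attract at the fastest possible rate. We use Izumi's theorem \cite{Re}: a divisorial valuation centred at a point $\xi$ of a normal variety is bounded on ${\cal O}_\xi$ by a multiple of any other valuation centred at $\xi$.

\hd{Lemma 4:} {\it Let $W$ be a maximal lc centre, with ideal $I$, and let $u$ be a valuation whose centre is contained in $W$. There is $c>0$ such that $u(f^{k*}I)\geq cq^k$ for all $k$.}

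\pf Take a divisorial lc place $v$ with centre $W$, and an effective Cartier divisor $H$ containing $W$. By (3), $v$ has an extension $w$ under $f^k$ with
$$w(I)\leq w(H)\leq Cq^{-k}.$$
By Lemma 3, $w$ is monomial along a stratum $\sigma$ with image $W$. Since $W$ is maximal, each $E_j$ containing $\sigma$ maps onto $W$. So the weights of $w$ are at most $w(I)$, and $w\leq Cq^{-k}w_\sigma$, where $w_\sigma$ has all its weights equal to one. There are finitely many $\sigma$, so Izumi's theorem gives $w\leq C'q^{-k}v$ on ${\cal O}_{X,W}$, with $C'$ independent of $k$. Therefore
$$v(I)=w(f^{k*}I)\leq C'q^{-k}v(f^{k*}I),$$
which is the assertion for $v$.

Now let $\xi\in W$ be the centre of $u$. On a resolution where $v$ is a divisor, choose a point of this divisor above $\xi$. The order at that point is a divisorial valuation centred at $\xi$, and is at least a positive multiple of $v$. It remains to apply Izumi's theorem at $\xi$.

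\medskip

Let $\pi:X\to B$ be an equivariant surjective morphism with connected fibres, possibly birational, and let $g$ be the endomorphism of $B$.

\hd{Proposition 2:} {\it a) Each non-exceptional prime divisor $P$ of $B$ is the image of exactly one prime divisor $G$ of $X$, and $G$ is not exceptional. Let $\mu_G$ be the multiplicity of $G$ in $\pi^*P$. The numbers $m_P=\mu_Gm_G$ define an orbifold divisor $\Delta_B$ for $g$.

b) Suppose that $B$ is $\Q$-factorial and $(B,\Delta_B)$ is klt. If $\Theta$ is adapted and no lc centre dominates $B$, then $(X,\Delta+\Theta)$ is klt.}

\pf a) Let $G$ be a prime divisor with image a divisor $P$, and let $P'$ be a component of $g^{-1}(P)$. The map $g$ is flat over the generic point of $P$, and the generic fibre of $\pi$ is geometrically integral. So the finite map $(f,\pi):X\to X\times_{\pi,B,g}B$ is surjective over this point, and some component $G'$ of $f^{-1}(G)$ has image $P'$.

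It follows that $P$ is exceptional if $G$ is. It also follows that the finitely many $P$ which are images of several divisors satisfy $(\ast)$, so they are exceptional.

For non-exceptional $P$ we have $e_{G'}\mu_G=e_{P'}\mu_{G'}$, and hence
$$\frac{e_{G'}}{m_G}-\frac1{m_{G'}}=\mu_{G'}\Big(\frac{e_{P'}}{m_P}-\frac1{m_{P'}}\Big).$$
By (1), the divisor $R_B=R_g+\Delta_B-g^*\Delta_B$ is effective.

b) The divisors of $X$ whose image is an exceptional divisor, or has codimension at least two, are exceptional by $(\ast)$. So they lie in $\Supp R$. Together with the last formula, and because $R_B$ is $\Q$-Cartier, this gives
$$\pi^{-1}(\Supp R_B)\subset\Supp R.$$

Suppose that $W$ is a maximal lc centre. By Lemma 3, $W_B=\pi(W)$ is not contained in $\Supp R_B$. Let $v$ be a divisorial lc place with centre $W$. As $W_B\neq B$, the restriction $u$ of $v$ to $\C(B)$ is divisorial. All the valuations $g^k_*u$ have centre $W_B$, and by (5) they all have the same log discrepancy for $(B,\Delta_B)$.

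Let $J$ be the ideal of $W_B$. Since $J{\cal O}_X$ is contained in the ideal of $W$, Lemma 4 gives $(g^k_*u)(J)\to\infty$. This is impossible, because $J$ has positive log canonical threshold on the klt pair $(B,\Delta_B)$.

\sect{4. The ramified case}

We need the minimal model program for lc pairs which are not $\Q$-factorial. Let $X\to B$ be a projective morphism and let $M=K+\Delta+\Theta$ be lc and not pseudo-effective over $B$. By \cite[Theorem 1.7]{HH}, some finite sequence of steps over $B$ ends with a Mori fibre space $X'\to B'$. Each step consists of the birational contraction $\varphi:X\to X_0$ of an $M$-negative extremal ray, followed by the small modification $X^+\to X_0$ on which $M$ is relatively ample.

By the contraction theorem, every $\Q$-Cartier divisor on $X$ is, up to $\Q$-linear equivalence, a multiple of $M$ plus a pull-back from $X_0$. In particular it remains $\Q$-Cartier on $X^+$.

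\hd{Lemma 5:} {\it After iteration, all the steps and the final fibration are equivariant. If $\Theta$ is adapted, so is its transform at each step.}

\pf The map $f_*$ permutes the extremal rays of the cone of curves. The $M$-negative ones are isolated, so by Lemma 1 each is fixed by an iterate. Then $f$ descends to $X_0$, and $f^*M-qM$ is $\Q$-linearly equivalent to a pull-back from $X_0$. By Lemma 2, $f$ lifts to $X^+$. The same descent applies to the final fibration.

Log discrepancies do not decrease, and they increase strictly for centres lying over the locus where $\varphi$ is not an isomorphism \cite[Lemma 3.38]{KM}. So each lc centre $W^+$ on $X^+$ is the transform of an lc centre $W$, at whose generic point $X\dashrightarrow X^+$ is an isomorphism. In particular $W^+\not\subset\Supp\Theta$. The extensions of a valuation with centre $W$ again have centre $W$, so $W^+$ is completely invariant.

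\hd{Proposition 3:} {\it Let $\pi:X\to B$ be an equivariant surjective morphism with connected fibres, and let $\Theta$ be adapted, with $-(K+\Delta+\Theta)$ ample over $B$. Suppose that some lc centre dominates $B$. Then there is an equivariant birational morphism $X_1\to X$ contracting exactly one divisor $E$. This divisor is an lc place dominating $B$, and $-E$ is $\Q$-Cartier and ample over $X$.}

\pf Let ${\cal C}$ be the cone of lc places whose centres dominate $B$, and let ${\cal D}$ be its space of rays. A general fibre of $\pi$ is an lc log Fano pair, so its dual complex is contractible \cite{Na,dFKX}. The polyhedron ${\cal D}$ is the quotient of this complex by a finite monodromy group. Hence ${\cal D}$ has the rational cohomology of a point.

Lift $f$ to a morphism between two log resolutions. The pull-backs of the $E_j$ are then monomial. With Lemma 3, this shows that $f_*$ is a continuous self-map of ${\cal C}$, linear with rational coefficients on each cone of a rational subdivision. By the Lefschetz fixed point theorem, there are $w\in{\cal C}$ and $\lambda>0$ with $f_*w=\lambda w$.

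Let $I$ be the ideal of a maximal lc centre containing the centre of $w$, and let $H$ be an effective Cartier divisor containing that lc centre. Apply Lemma 4 to $w$, and (2) to a monomial valuation with larger integral weights. We get
$$cq^k\leq w(f^{k*}I)=\lambda^kw(I)\leq w(f^{k*}H)\leq Cq^k.$$
So $\lambda=q$. The equation $f_*w=qw$ is linear and rational on a cone containing $w$, so it has a rational solution. We obtain a divisorial lc place $v=\ord_E$ in ${\cal C}$ with $f_*v=qv$. It is not a divisor on $X$, since $\Delta+\Theta$ has no component of coefficient one.

Take a $\Q$-factorial dlt modification $(Y,D_Y)$ of $(X,\Delta+\Theta)$ on which $E$ appears. By \cite[Theorem 1.1]{Bi}, the pair $(Y,D_Y-E)$, whose log canonical class over $X$ is $-E$, has a good minimal model over $X$. Let $X_1\to X$ be its relative ample model. Then $-E$ is relatively ample, and $X_1\to X$ is an isomorphism outside $E$.

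It remains to lift $f$. Let $h:X_1'\to X_1$ be the normalization of $X_1$ in the field extension given by $f$. For small rational $\varepsilon>0$, the divisor $N=L-\varepsilon E$ is ample on $X_1$. On a common resolution of $X_1$ and $X_1'$, consider the pull-backs $P$ of $h^*N$ and $Q$ of $qN$. Then
$$Q-P\equiv G=\varepsilon(h^*E-qE).$$
The divisor $G$ is contracted in $X$, and its coefficient along $E$ is zero because $f_*v=qv$. So it is contracted in $X_1$. Since $-G$ is nef over $X_1$, we have $G\geq 0$. Now $P$ and $Q$ are nef and $P^n=q^nN^n=Q^n$, so
$$0=Q^n-P^n=\sum_{i=0}^{n-1}G\cdot P^i\cdot Q^{n-1-i}\geq G\cdot P^{n-1}\geq 0.$$
Thus $G$ is also contracted in $X_1'$. It is nef over $X_1'$, so $G=0$. Hence $P\equiv Q$ and $X_1'=X_1$.

\hd{Proposition 4:} {\it If $R\neq 0$, there is a model $X'$ with an adapted boundary $\Theta'$, and an equivariant fibration $X'\to B'$ with $\dim B'<n$, such that no lc centre dominates $B'$.}

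\pf Consider all models with an adapted boundary $\Theta$ and an equivariant fibration $\pi$ onto a base $B$ of dimension $<n$, such that $-(K+\Delta+\Theta)$ is $\pi$-ample. They exist by Proposition 1 and Lemma 5. Let $r$ be the largest rational rank of an lc place whose centre dominates $B$, with $r=0$ if there is none. Choose the model, which we call $X$, so that $r$ is minimal. We suppose that $r>0$ and derive a contradiction.

Let $\Gamma\geq 0$ be a general ample $\Q$-divisor with $K+\Delta+\Theta+\Gamma\sim_\Q 0$ over $B$. Adding $\Gamma$ does not change the lc places, and $\Gamma$ contains no lc centre. Take $X_1$ and $E$ from Proposition 3, and keep the same letters for strict transforms. Then $(X_1,\Delta+\Theta+\Gamma+E)$ is crepant over $(X,\Delta+\Theta+\Gamma)$.

Since $E$ is $\Q$-Cartier, the lc centres of $(X_1,\Delta+\Theta+\Gamma)$ are not contained in $E$. So $\Theta+\Gamma$ is adapted on $X_1$. Moreover
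$$K_{X_1}+\Delta+\Theta+\Gamma\sim_\Q -E\quad\mbox{over }B,$$
and this divisor is not pseudo-effective over $B$. Run the program for it over $B$. By Lemma 5 we reach an equivariant Mori fibre space $X'\to B'$, on which $\Theta+\Gamma$ is adapted.

On $X'$ the divisor $E$ is ample over $B'$; in particular it has not been contracted. The divisor $\Gamma$ is $\Q$-Cartier and big over $B$. As the relative Picard number is one, $\Gamma$ is ample over $B'$ too. All the steps are crepant for $\Delta+\Theta+\Gamma+E$. We conclude that:

(i) $\Theta$ is adapted on $X'$, and $-(K+\Delta+\Theta)$ is ample over $B'$;

(ii) $(X',\Delta+\Theta+E)$ is lc and log Fano over $B'$, and its lc places are among those of $(X,\Delta+\Theta)$.

By (i) and the minimality of $r$, the pair $(X',\Delta+\Theta)$ has an lc place $w$ of rational rank $\geq r$ whose centre $W$ dominates $B'$. By (ii) we have $w(E)=0$, and $w$ is an lc place of $(X',\Delta+\Theta+E)$.

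On an lc log Fano pair, any union of lc centres is connected. This follows from the vanishing of $H^1$ of its ideal sheaf \cite{Fu}. So $W$ meets $E$ in the general fibre of $X'\to B'$.

Let $\mu$ be a dlt modification of $(X',\Delta+\Theta+E)$. The centre $S$ of $w$ on it is a stratum of codimension $\geq r$. The divisor $\mu^*E$ is supported in the reduced boundary and does not contain $S$, but it meets $S$ over the general point of $B'$. So there is a stratum of codimension $\geq r+1$ dominating $B'$. It carries lc places of rational rank $\geq r+1$. By (ii) these are lc places of $(X,\Delta+\Theta)$ dominating $B$, contrary to the definition of $r$.

\sect{5. The unramified case}

In this section $R=0$, that is, $e_Pm_P=m_{f(P)}$ for all $P$. By Proposition 1, $(X,\Delta)$ is lc and $K+\Delta\equiv 0$. Let $\Sigma$ be the union of the lc centres and $V=X\setminus\Sigma$. The set $\Sigma$ is completely invariant, of codimension at least two. It need not be empty:

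\hd{Example:} Let $M$ be a symmetric line bundle of degree three on an elliptic curve $C$, and let $L_1,L_2$ be its two pull-backs to $A=C\times C$. Multiplication by $m$ on $A$, together with the $m^2$-th power map on the fibres, gives an endomorphism of $\p(L_1\oplus L_2)$. It is ramified only along the two obvious sections. Contracting these onto curves, we obtain the join of two plane cubics in $\p^5$. This threefold has a quasi-\'etale polarized endomorphism and is not klt.

\hd{Proposition 5:} {\it If $\Sigma\neq\emptyset$, there is an equivariant birational morphism $X'\to X$ which contracts a divisor.}

\medskip

We assume $\Sigma\neq\emptyset$ and prove three lemmas first. Call $x$ an {\it orbifold point} if the germ $(X,x)$ is the quotient of a smooth germ by a finite group, with branching indices exactly the $m_P$.

\hd{Lemma 6:} {\it $V$ is the set of orbifold points, and $f:V\to V$ is a covering of orbifolds. After iteration, $V$ is exhausted by compact sets $V_0$ with $f^{-1}(V_0)\subset V_0$.}

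\pf Each germ $(X,x)\to(X,f(x))$ is an orbifold covering outside a set of codimension two. A ball remains simply connected when such a set is removed. So $x$ is an orbifold point if and only if $f(x)$ is, and then $f$ lifts to an isomorphism of charts. The non-orbifold points therefore form a completely invariant closed algebraic set. It contains $\Sigma$, since orbifold points are klt.

Suppose that a component $W$ of this set is not contained in $\Sigma$. We may assume $W$ completely invariant. A general point $y\in W$ is klt and has at most $q^{k\dim W}$ inverse images under $f^k$. One of them has local degree at least $q^k$. So the regional orbifold fundamental group at $y$ has subgroups of arbitrarily large index. But this group is finite, by Braun's theorem \cite{Br} applied to the index one cover.

Let $I$ be the ideal of $\Sigma$. Apply Lemma 4 to the finitely many Rees valuations of $I$. It shows that, after iteration, $f^*I$ is contained in the integral closure of $I^2$. Let $\delta$ be the sum of the norms of sections generating an ample twist of $I$. Then $\delta\circ f\leq C\delta^2$, and we can take $V_0=\{\delta\geq\varepsilon\}$ for all small $\varepsilon$.

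\medskip

Let $p:\tilde V\to V$ be the universal orbifold covering and $\Gamma$ its group, which is finitely generated. On a resolution of $X$, the rational map induced by $f$ has dynamical degrees $q^j$, so its topological degree is dominant. Its repelling periodic points are therefore Zariski dense \cite{DNT}. After iteration, $f$ has a repelling fixed point $x_0$ in the smooth locus of $X$, outside $\Delta$. Choose $o\in p^{-1}(x_0)$. Then $f$ lifts to an automorphism $\tilde f$ of $\tilde V$ fixing $o$. Put $h=\tilde f^{-1}$.

\hd{Lemma 7:} {\it $\tilde V\cong\C^n$. For every compact $T\subset\tilde V$, the diameter of $ph^k\gamma(T)$ in $X$ tends to zero as $k\to\infty$, uniformly in $\gamma\in\Gamma$.}

\pf We adapt an argument of Ueda \cite{U}. Give $L^{-1}$ its canonical continuous metric, for which the isomorphism $f^*L\cong L^q$ is an isometry. Each map $\beta=ph^k\gamma$ satisfies $f^k\beta=p$. On a simply connected chart, take a nowhere vanishing section $s$ of $p^*L^{-1}$. A $q^k$-th root of $s$ is a lift $\hat\beta$ of $\beta$ to the affine cone over $X$, and
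$$\|\hat\beta\|=\|s\|^{1/q^k}.$$
Hence these maps $\beta$ form a normal family. As $k\to\infty$, the limits of their lifts take values in the compact set where the norm is one.

The maps $ph^k$ tend to $x_0$ near $o$, so they do so locally uniformly on $\tilde V$. For a compact connected set containing $o$, its image under $h^k$ is connected, contains $o$, and projects close to $x_0$. Therefore $h^k\to o$. Thus $\tilde V$ is a manifold and is the basin of an attracting fixed point of an automorphism. It follows that $\tilde V\cong\C^n$ \cite{RR}.

We can now choose $s$ on the whole of $\tilde V$. Every limit of the $\hat\beta$, as $k\to\infty$, is a bounded entire map, hence constant. This gives the second assertion.

\hd{Lemma 8:} {\it $\Gamma$ is virtually nilpotent.}

\pf We use the counting argument of Franks and Shub for expanding maps (see \cite{Gr}). Give $\tilde V$ a complete $\Gamma$-invariant Riemannian metric. Join $o$ by paths to its translates under a finite generating set. Choose $V_0$ as in Lemma 6, containing the images of these paths. The set $\tilde V_0=p^{-1}(V_0)$ is mapped into itself by $h$, and $\Gamma$ acts on it cocompactly.

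A connected subset of $\tilde V$ which meets $\tilde V_0$, and whose image in $X$ has small enough diameter, has diameter at most $1/2$. So by Lemma 7 there is $k$ such that $h^k$ maps each closed unit ball centred in $\tilde V_0$ to a set of diameter at most $1/2$.

Call a {\it chain} a sequence in $\tilde V_0$ with steps of length at most one. If two points are joined by a chain of $2l$ steps, their images under $h^k$ are joined by a chain of $l$ steps. If $\gamma$ has word length $|\gamma|$, then $o$ and $\gamma o$ are joined by a chain of at most $C|\gamma|$ steps. Consequently, if $C|\gamma|\leq 2^j$, the point $h^{kj}(\gamma o)$ lies in the closed unit ball about $o$.

These points are distinct for distinct $\gamma$, and they lie above $f^{-kj}(x_0)$, which has at most $q^{nkj}$ elements. A fibre of $p$ meets the unit ball in a bounded number of points. So $\Gamma$ has polynomial growth, and Gromov's theorem \cite{Gr} applies.

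\medskip

\noindent{\it Proof of Proposition 5:} By Lemma 8, $\Gamma$ has a torsion-free nilpotent subgroup of finite index, say $N$. The intersection $\Gamma_1$ of all subgroups of index at most $N$ is normal, torsion-free, nilpotent and of finite index. It is preserved by every endomorphism of $\Gamma$, in particular by $\gamma\mapsto\tilde f\gamma\tilde f^{-1}$.

The manifold $V_1=\tilde V/\Gamma_1$ extends to a finite Galois cover $X_1\to X$, to which $f$ lifts. The complement of $V_1$ in $X_1$ has codimension at least two, and $K_{X_1}$ is the pull-back of $K+\Delta$.

Let $\alpha:X_1\dashrightarrow A$ be the Albanese map, which is regular on $V_1$, and let $X_2$ be its normalized graph. Both $f$ and $\Gamma/\Gamma_1$ act on $X_2$, and $f$ descends to $X'=X_2/(\Gamma/\Gamma_1)$. It is enough to show that $X_2\to X_1$ contracts a divisor. Suppose that it does not, so that $X_2\setminus V_1$ has codimension at least two.

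If $\alpha$ is generically finite, a resolution of $X_1$ has a non-zero holomorphic $n$-form. Its divisor on $X_1$ is effective and numerically trivial, hence zero. So $X_1$ is canonical and $(X,\Delta)$ is klt, contrary to our assumption.

Otherwise a general fibre of $X_2$ over its image in $A$ has positive dimension, and meets $X_2\setminus V_1$ in codimension at least two. A general complete intersection in this fibre gives a non-constant map $C\to V_1$ from a smooth complete curve, with $\alpha(C)$ a point.

The Malcev Lie algebras of $\pi_1(C)$ and $\pi_1(V_1)=\Gamma_1$ carry functorial mixed Hodge structures \cite{Mo,Ha}. In each of them, $W_{-2}$ is the kernel of the map to $H_1$ of the Albanese variety. For $C$ this kernel is the commutator subalgebra. Let ${\mathfrak h}$ be the image of the algebra of $C$. Since $\alpha(C)$ is a point, ${\mathfrak h}\subset W_{-2}$. Morphisms of mixed Hodge structures are strict, so ${\mathfrak h}$ is the image of the commutator subalgebra, that is, ${\mathfrak h}=[{\mathfrak h},{\mathfrak h}]$. Being nilpotent, ${\mathfrak h}$ is zero.

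As $\Gamma_1$ is torsion-free and nilpotent, the map $\pi_1(C)\to\Gamma_1$ is trivial. The complete curve $C$ then lifts to $\tilde V=\C^n$, which is absurd.

\sect{6. Proofs of the theorems}

\noindent{\it Proof of Theorem 1:} We prove the following statement by induction on $n$; Theorem 1 is the case $\Delta=0$.

\medskip
{\it For every orbifold divisor $\Delta$ there is, after iteration, an equivariant birational morphism $Z\to X$ with $Z$ $\Q$-factorial and $(Z,\Delta)$ klt.}
\medskip

It suffices to find some model $X'$ and some $\Theta\geq 0$ with $(X',\Delta+\Theta)$ klt. Indeed, $X'$ then has a small $\Q$-factorialization $Z'$ \cite{BCHM}, which is a model by Lemma 2, and $(Z',\Delta)$ is klt. Apply Proposition 1 to the normalized graph of $X\dashrightarrow Z'$. We obtain a model with an adapted boundary and with morphisms to both $X$ and $Z'$. It is klt by Proposition 2 b), applied to the birational morphism to $Z'$. A small $\Q$-factorialization of it is the required $Z$.

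Suppose that $R=0$. Either $(X,\Delta)$ is klt and we are done, or Proposition 5 gives a model with a contracted divisor. That divisor is exceptional, so $R\neq 0$ on the new model. We may therefore assume $R\neq 0$.

Take $X'\to B'$ and $\Theta'$ from Proposition 4. If $B'$ is a point, then $(X',\Delta+\Theta')$ is klt and we are done. Otherwise give $B'$ the orbifold divisor of Proposition 2 a). By induction there is an equivariant birational morphism $B''\to B'$ with $B''$ a $\Q$-factorial klt orbifold. Apply Proposition 1 to the normalized graph of $X'\dashrightarrow B''$. This gives a model $X''$ with an adapted boundary $\Theta''$ and a fibration $X''\to B''$. The orbifold divisor which it induces on $B''$ is the one just considered, because the construction involves only non-exceptional divisors.

Over a dense open subset of $B'$, the morphism $X''\to X'$ is small and $(X',\Delta+\Theta')$ is klt. Over this subset, $(X'',\Delta)$ is therefore klt wherever $K+\Delta$ is $\Q$-Cartier. At the generic point of an lc centre of $(X'',\Delta+\Theta'')$, however, $K+\Delta$ is $\Q$-Cartier and not klt. So no such centre dominates $B''$. By Proposition 2 b), the pair $(X'',\Delta+\Theta'')$ is klt. This completes the induction.

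\medskip

\noindent{\it Proof of Theorem 2:} Take $Z\to X$ from Theorem 1. By \cite[Theorems 1.3 and 1.5]{Y1}, the $\Q$-factorial klt variety $Z$ has a quasi-\'etale cover $Z'$, to which an iterate of $f$ lifts, such that the Albanese morphism $Z'\to A$ is a fibration and $Z'$ is of Fano type over $A$.

Let $X'$ be the normalization of $X$ in $\C(Z')$. Every prime divisor of $X$ is a divisor on $Z$, so $X'\to X$ is quasi-\'etale. The iterate of $f$ lifts to $X'$. Since $Z'$ is klt, $A$ is also the Albanese variety of a resolution. Finally $Z'\to Y$ is a birational morphism over $A$, and birational contractions preserve the property of being of Fano type over $A$ \cite[\S 2]{Y1}.

\medskip

\noindent{\it Proof of Corollary 1:} If $A$ is a point, then $X'$ is of Fano type, and so is its finite image $X$ \cite{FG}. Suppose that the smooth locus of $X$ has finite fundamental group. The same then holds for the smooth locus of $X'$ and for a resolution of $X'$, so $A$ is a point. The converse is Braun's theorem \cite{Br}.

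Now let $x$ be a completely invariant point at which $X$ is klt. Then $X'$ has rational singularities above $x$, so its Albanese map is regular there. The inverse image $S$ of $x$ in $Y$ is thus a finite completely invariant set. The endomorphism $f_A$ of $A$ is \'etale, so $f$ maps every fibre of $Y\to A$ onto a fibre, as in the proof of Proposition 2 a). Hence the image of $S$ in $A$ contains its own inverse image under $f_A$. This forces $q^{\dim A}=\deg f_A=1$, so $A$ is a point.

\medskip

\noindent{\it Proof of Corollaries 2 and 3:} By \cite[Theorem 1.2]{Y2}, if $D_Z\geq 0$ is a $\Q$-divisor on the $\Q$-factorial variety $Z$ with $R_f+D_Z-f^*D_Z\geq 0$, there is $D'\geq D_Z$ with $(Z,D')$ lc and $K_Z+D'\sim_\Q 0$. Taking $D_Z=0$ and pushing $D'$ down to $X$ gives Corollary 3.

For Corollary 2, let $D_Z$ be the strict transform of $D$ plus the reduced sum of the divisors contracted by $Z\to X$. Each of these satisfies $f^*E=qE$ after iteration, so $R_f+D_Z=f^*D_Z$ on $Z$. By Lemma 1, $K_Z+D_Z\equiv 0$. Hence $D'=D_Z$, and $(Z,D_Z)$ is a log Calabi--Yau pair preserved by $f$. As $Z$ is klt, \cite[Theorem 1.4]{MYY} provides a further birational modification which is a finite quotient of a toric log Calabi--Yau fibration over an abelian variety.

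\end{document}
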